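\documentclass{amsart}
\usepackage{amssymb, hyperref, fullpage}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathrm N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
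\newcommand{\bs}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Multiplicative Fourier expansions and a converse theorem for GL(2) over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves a converse theorem for $GL(2)$ which uses no ramified twists, over the fields for which the usual group theoretic argument fails: the imaginary quadratic fields and $\Q$. Suppose that a multiplicative function on ideals has the size and the first few moments at primes of the coefficients of a cusp form, and has one Euler factor of Steinberg type. It is shown that if its unramified twists satisfy functional equations of degree two, then away from the level it is the system of Hecke eigenvalues of a cuspidal automorphic representation. Neither the Ramanujan conjecture nor the Hecke relations are assumed, and every hypothesis is known to hold for cusp forms with a Steinberg component. The proof uses a Matom\"aki--Radziwi\l\l{} theorem for the cuspidal spectrum and an estimate for Rankin--Selberg sums, beyond the convexity range, which is uniform in both forms.
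\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Stark asked at which cusps the Fourier coefficients of a newform are multiplicative, and Goldfeld, Hundley and Lee \cite{GHL} studied this by factoring the adelic Whittaker function. Our subject is the opposite question.
\vskip 10pt
\centerline{\it If a Fourier series has multiplicative coefficients, and has an expansion at a second cusp, is it automorphic?}
\vskip 10pt

An expansion at the cusp $0$ amounts to functional equations for the twists of the associated Dirichlet series by unramified Hecke characters. Over $\Q$ this is a single functional equation. The converse theorems of Weil \cite{Weil} and Jacquet--Langlands \cite{JL} require ramified twists as well. When the base field has infinitely many units, Li and Zhang \cite{LZ}, building on \cite{CPS}, have shown that unramified twists are enough for an Euler product of degree two. The reason is that the stabilizers of the two cusps then generate a lattice.

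This leaves the imaginary quadratic fields and $\Q$, where at large level the two stabilizers generate a group of infinite covolume. Over $\Q$, Conrey and Farmer \cite{CF} proposed that an Euler product should make up for the missing twists; see also \cite{Bettin}. Booker, Lee and Zubrilina \cite{BLZ} recently proved that there are finitely many such Euler products of given level, weight and rate of growth, and obtained modularity for the levels $N\le 36$ other than $29$ and $31$. We know of no corresponding result at large level over an imaginary quadratic field.

Our main result, Theorem~\ref{t:main}, gives a positive answer over all of these fields, with no bound on the level. It has two kinds of hypotheses in addition to the functional equations. The coefficients must satisfy size and unitarity conditions, and one Euler factor must look like that of a Steinberg representation. We have not been able to remove these, so the conjecture in its most general form is not settled here. They do hold unconditionally for every cusp form with a Steinberg component, and so we obtain a characterization of such forms (Corollary~\ref{c:main}). The Hecke relations are part of the conclusion.

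We do not try to generate a lattice. In section~\ref{s:cusp} we show that the Fourier series is asymptotically invariant under $GL(2,F)$, in mean square near the boundary. For this we approximate the series, at two cusps at once, by an average of its dilates by primes in one ray class. This is in the spirit of K\'atai's use of the Tur\'an--Kubilius inequality \cite{Katai}. The shifted convolution sums which arise are bounded in section~\ref{s:mean} by taking absolute values, following an idea of Holowinsky \cite{Hol}. In section~\ref{s:corr} we deduce that the coefficients of norm at most $T$ correlate fully with a family of about $T$ cusp forms.

It remains to isolate one form which does not depend on $T$. The analogous statement for $GL(1)$ is a conjecture of K\'atai proved by Klurman \cite{Klurman}. In section~\ref{s:MR} we adapt the method of Matom\"aki and Radziwi\l\l{} \cite{MR} in order to cut the family down to $T^{o(1)}$ forms. Theorem~\ref{t:RS} shows that their Hecke eigenvalues remain orthogonal at the shorter length $T^{1-\delta}$. This is an estimate of subconvex strength in which both forms vary and the conductor may drop. Related bounds are in \cite{MV}, \cite{Nelson} and \cite{Wang}; we give a direct proof of the uniform version that we need, using ideas from \cite{Venkatesh} and \cite{NV}. In the last section, multiplicativity at large primes links the different values of $T$.

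\section{Multiplicative coefficients and unramified twists}\label{s:statement}

Let $F$ be an imaginary quadratic field or $\Q$, with degree $d$, ring of integers $\cO$, different $\fd$ and adeles $\A=\A_f\times F_\infty$. We write $|\cdot|$ for the idelic modulus and $\|\cdot\|$ for the usual absolute value on $F_\infty$, so that $|y|=\|y\|^d$ for $y\in F_\infty$. Let $\psi$ be the character of $F\bs\A$ with $\psi_\infty(x)=e^{2\pi i\operatorname{Tr}x}$. The letter $\fp$ denotes a prime ideal, and $\varpi_\fp$ a uniformizer at $\fp$.

Fix a nonzero ideal $\fn$, a unitary Hecke character $\omega$ of conductor dividing $\fn$, and an irreducible generic unitary representation $\pi_\infty$ of $GL(2,F_\infty)$ with central character $\omega_\infty$. Let $\lambda$ be a multiplicative function on the nonzero ideals of $\cO$. Functions on ideals are extended by zero to fractional ideals. Implied constants may depend on all of these data.

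\begin{definition}\label{d:FE}{\bf (Unramified functional equations)}
We say that $\lambda$ satisfies the unramified functional equations if there is a function $\lambda^*$ on ideals, of polynomial growth, with the following property. For every unitary Hecke character $\chi$ which is unramified at all finite places, the functions
$$\Lambda(s,\chi)=L(s,\pi_\infty\otimes\chi_\infty)\sum_\fm\frac{\lambda(\fm)\chi(\fm)}{\N\fm^s},\qquad
\Lambda^*(s,\chi)=L(s,\widetilde\pi_\infty\otimes\chi_\infty)\sum_\fm\frac{\lambda^*(\fm)\chi(\fm)}{\N\fm^s}$$
continue to entire functions, bounded in vertical strips, and
$$\Lambda(s,\chi)=\epsilon(s,\pi_\infty\otimes\chi_\infty,\psi_\infty)\,\chi(\fn\fd^2)\,\N(\fn\fd^2)^{\frac12-s}\,\Lambda^*(1-s,\chi^{-1}).$$
\end{definition}

The root number has been absorbed into $\lambda^*$, which need not be multiplicative. Put
$$\theta_j(x)=\sum_{\N\fp\le x}|\lambda(\fp)|^{2j}\log\N\fp .$$
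For a cuspidal automorphic representation $\sigma$ of $GL(2,\A)$, let $\lambda_\sigma(\fm)$ be the coefficients of its $L$-series.

\begin{theorem}\label{t:main}
Suppose that $\lambda$ satisfies the unramified functional equations, and that
\begin{itemize}
\item[(a)] $\lambda(\fm)\ll\N\fm^{1/8}$, and $\lambda(\fp)=\omega(\fp)\ov{\lambda(\fp)}$ for $\fp\nmid\fn$;
\item[(b)] $\theta_1(x)=x+O(x/\log^2x)$, \ $\theta_2(x)\sim 2x$, \ $\theta_3(x)\sim5x$, \ and $\theta_4(x)\ll x$;
\item[(c)] for some prime $\fp_0\mid\fn$ we have $0<|\lambda(\fp_0)|<1$ and $\lambda(\fp_0^k)=\lambda(\fp_0)^k$ for all $k\ge0$.
\end{itemize}
Then there is a cuspidal automorphic representation $\sigma$ of $GL(2,\A)$, with central character $\omega$ and conductor dividing $\fn$, such that
$$\lambda(\fm)=\lambda_\sigma(\fm)\qquad\text{for all $\fm$ prime to $\fn$.}$$
\end{theorem}

\begin{corollary}\label{c:main}
Let $\pi=\bigotimes_v\pi_v$ be an irreducible admissible generic unitary representation of $GL(2,\A)$ with automorphic central character and conductor $\fn$. Assume that some finite component of $\pi$ is an unramified twist of the Steinberg representation, and let $\lambda(\fm)$ be the coefficients of the $L$-series of $\pi$. If $\pi$ is cuspidal automorphic, then $\lambda$ satisfies the unramified functional equations, {\rm(a)} and {\rm(b)}. Conversely, if $\lambda$ satisfies these conditions, then there is a cuspidal automorphic $\sigma$ with $\sigma_\fp\cong\pi_\fp$ for all $\fp\nmid\fn$.
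\end{corollary}

\begin{proof}
At the Steinberg prime, (c) holds with $|\lambda(\fp_0)|=\N\fp_0^{-1/2}$. So the second assertion follows from Theorem~\ref{t:main}. Now let $\pi$ be cuspidal. The functional equations are those of \cite{JL}, and (a) follows from \cite{BB} and unitarity. The Steinberg component prevents $\pi$ from being dihedral, tetrahedral or octahedral, so its first four symmetric powers are cuspidal \cite{KS}. The prime number theorems for their Rankin--Selberg convolutions give (b). The error term for $\theta_1$ comes from the standard zero-free regions of $\zeta_F(s)$ and $L(s,\operatorname{Ad}\pi)$.
\end{proof}

\begin{remark}
Hypothesis {\rm(c)} is used only to discard the non-cuspidal spectrum, in Step 2 of the proof of Proposition~\ref{p:corr}.
\end{remark}

For the rest of the paper we assume the hypotheses of Theorem~\ref{t:main}.

\section{Mean values and shifted convolutions}\label{s:mean}

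In this section let $g=|\lambda|^2$ and $Z_\fp=\sum_{k\ge0}g(\fp^k)\N\fp^{-k}$.

\begin{lemma}\label{l:mean}
There is a constant $c_\cO>0$ such that the following hold, with $c_\fq=c_\cO\prod_{\fp\mid\fq}Z_\fp^{-1}$.
\begin{itemize}
\item[(1)] If $g'\ge0$ is multiplicative, $g'(\fp)\le3g(\fp)$ and $g'(\fp^k)\ll\N\fp^{k/3}$, then
$$\sum_{\N\fm\le x}g'(\fm)\ll x\exp\Big(\sum_{\N\fp\le x}\frac{g'(\fp)-g(\fp)}{\N\fp}\Big).$$
\item[(2)] $\sum_{\N\fm\le x,\ (\fm,\fq)=1}g(\fm)=c_\fq x+O_\fq(x/\log x)$.
\item[(3)] If $E$ is the union of a proportion $\eta$ of the ray classes modulo $\fq$, then
$$\limsup_{x\to\infty}\frac1x\sum_{\N\fm\le x,\ \fm\in E}g(\fm)\le\sqrt{2\eta}\,c_\fq.$$
\end{itemize}
\end{lemma}

\begin{proof}
Writing $\log\N\fm$ as a sum over the prime powers exactly dividing $\fm$ gives
\begin{equation}\label{e:cheb}
\sum_{\N\fm\le x}g'(\fm)\log\N\fm=\sum_{\N(\fm\fp)\le x}g'(\fm)g'(\fp)\log\N\fp+O\Big(\sum_{\N\fm\le x}g'(\fm)\Big(\frac x{\N\fm}\Big)^{9/10}\Big).
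\end{equation}
As $\log(x/\N\fm)\le x/\N\fm$, it follows that $\log x\sum_{\N\fm\le x}g'(\fm)\ll x\sum_{\N\fm\le x}g'(\fm)/\N\fm$. Bound the last sum by its Euler product. Since $\sum_{\N\fp\le x}g(\fp)/\N\fp=\log\log x+O(1)$, we obtain (1).

Next let $g'$ be the restriction of $g$ to the ideals prime to $\fq$. Let $M(x)$ be the sum in (2), and $I(x)=\int_1^xM(u)u^{-2}du$. By (1), (b) and \eqref{e:cheb}, we have $M(x)\log x=xI(x)+O(x)$. Thus the derivative of $I(x)/\log x$ is $O(1/(x\log^2x))$, and $I(x)=c_\fq\log x+O(1)$ for some $c_\fq$. This is the limit of $(s-1)\sum g'(\fm)\N\fm^{-s}$ as $s\to1^+$. The Euler product shows that it is positive and depends on $\fq$ as stated, which proves (2).

For (3), insert the conditions $\fm\in E$ on the left and $\fm\fp\in E$ in the main term of \eqref{e:cheb}. By Cauchy's inequality, (b), and the prime number theorem for ray classes, the sum over $\N\fp\le u$ is then at most $(\sqrt{2\eta}+o(1))u$. Summing over $\fm$ gives (3).
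\end{proof}

\begin{lemma}\label{l:div}
For every Hecke character $\chi\ne1$ of finite order,
$$\sum_\fp\frac{(|\lambda(\fp)|-1)^2}{\N\fp}=\infty\qquad\text{and}\qquad\sum_{\chi(\fp)\ne1}\frac{|\lambda(\fp)|^2}{\N\fp}=\infty.$$
\end{lemma}

\begin{proof}
Let $\mathbb E$ denote the mean over $\N\fp\le x$ with weight $\log\N\fp$. If the first series converges, then $\mathbb E(|\lambda|-1)^2\to0$ along some sequence of $x$. By Cauchy's inequality $\mathbb E g^2\to1$, contrary to (b). Suppose that the second series converges, and let $r\ge2$ be the order of $\chi$. Along some sequence of $x$ we have $\mathbb E(g-r\mathbf 1_{\chi=1})^2\to2-r$. So $r=2$ and this limit is zero. Since $\mathbb Eg^4\ll1$, it follows that $\mathbb Eg^3\to4$, again contrary to (b).
\end{proof}

\begin{proposition}\label{p:shift}
For fractional ideals $\fa,\fb$ and $\beta\in F^\times$,
$$\sum_{\alpha\in F\setminus\{0,-\beta\},\ \|\alpha\|^d\le x}\big|\lambda(\alpha\fa)\,\lambda((\alpha+\beta)\fb)\big|=o(x).$$
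\end{proposition}

\begin{proof}
Let $\fq$ be a squarefree ideal whose prime factors do not occur in $\fa$, $\fb$ or $\beta$. Let $\nu_\fp$ be the probability measure on $\cO/\fp$ which gives mass $1-Z_\fp^{-1}$ to $0$ and is uniform elsewhere, and let $\nu=\prod_{\fp\mid\fq}\nu_\fp$. We claim that for $E\subset\cO/\fq$,
\begin{equation}\label{e:abscont}
\limsup_{x\to\infty}\frac1x\sum_{\|\alpha\|^d\le x,\ \alpha\bmod\fq\,\in E}g(\alpha\fa)\ll_\fa\nu(E)^{1/2},
\end{equation}
uniformly in $\fq$. Write $\alpha\fa=\fe\fm$ with $\fe\mid\fq^\infty$ and $(\fm,\fq)=1$. Among the residues which vanish at exactly the primes dividing $\fe$, let $\eta_\fe$ be the proportion lying in $E$. For fixed $\fe$, the ideal $\fm$ is confined to a proportion $O(\eta_\fe)$ of the ray classes modulo $\fq$. By Lemma~\ref{l:mean} and dominated convergence, the left side of \eqref{e:abscont} is $\ll c_\fq\sum_\fe g(\fe)\N\fe^{-1}\eta_\fe^{1/2}$. Cauchy's inequality now gives the claim.

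Put $\mathcal H=\sum_r\sqrt{\nu(r)\nu(r+\beta)}$ and $E=\{r:\nu(r)\le\nu(r+\beta)\}$. Both $\nu(E)$ and $\nu(E^c+\beta)$ are at most $\mathcal H$. Split the sum in the proposition according as $\alpha\bmod\fq$ lies in $E$ or not. Cauchy's inequality and \eqref{e:abscont}, for $\fa$ and for $\fb$, bound it by $O(\mathcal H^{1/4}x)$ for large $x$. Finally,
$$\mathcal H=\prod_{\fp\mid\fq}\Big(1-\big(\sqrt{\nu_\fp(0)}-\sqrt{\nu_\fp(1)}\big)^2\Big)\le\prod_{\fp\mid\fq}\Big(1-\frac{(|\lambda(\fp)|-1)^2}{2\N\fp}+O(\N\fp^{-3/2})\Big),$$
and by Lemma~\ref{l:div} this can be made arbitrarily small.
\end{proof}

\section{The Fourier expansion at a second cusp}\label{s:cusp}

Let $G=GL(2)$, with center $Z$ and upper triangular subgroup $B$, and put
$$n(x)=\sm1x01,\qquad n^-(x)=\sm10x1,\qquad a(y)=\sm y001,\qquad w_0=\sm01{-1}0.$$
Let $K$ be the group of matrices in $G(\widehat\cO)$ with bottom row congruent to $(0,1)$ modulo $\fn$. Define $W_f$ on $B(\A_f)K$ by
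$$W_f\big(z\,n(x)a(y)k\big)=\omega(z)\psi(x)\,\lambda(y\fd)\,\N(y\fd)^{-1/2}.$$
Let $W$ be a nonzero element of the $\psi_\infty$-Whittaker model of $\pi_\infty$, finite under the standard maximal compact subgroup. Since $\pi_\infty$ is unitary, there is $\eta_0>0$ such that for every $A$, uniformly for $h$ in compact sets,
\begin{equation}\label{e:Wbound}
W(a(y)h)\ll\min(|y|^{\eta_0},|y|^{-A}).
\end{equation}
Put $\mathbf W=W_f\otimes W$. The Fourier series attached to $\lambda$ is
$$U(g)=\sum_{\alpha\in F^\times}\mathbf W(a(\alpha)g),\qquad\big(g\in B(\A_f)K\times G(F_\infty)\big).$$
It is left $B(F)$-invariant and right $K$-invariant. The functional equations enter only through the next lemma.

\begin{lemma}\label{l:second}
Let $\xi\in\A_f^\times$ generate an ideal divisible by $\fn$, and let $g=(a(\xi),h)$. Then $U(n^-(1)g)=U(g)$.
\end{lemma}

\begin{proof}
For $y\in\A_f^\times$ and $h\in G(F_\infty)$, the expansion at the cusp $0$ is
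$$U(a(y),h)=\sum_{\alpha\in F^\times}\frac{\lambda^*(\fb_\alpha)}{\N\fb_\alpha^{1/2}}\,W(w_0a(\alpha)h),\qquad\fb_\alpha=(\alpha y)^{-1}\fn\fd.$$
To see this, translate both sides on the left by $a(t)$ and take Mellin transforms over $t\in F^\times\bs\A^\times$. The transforms vanish at ramified characters. At unramified characters they agree, by Definition~\ref{d:FE} and the local functional equation of $\pi_\infty$. The identity follows by Mellin inversion, exactly as in \cite{JL}, \S11, or \cite{LZ}, Theorem 3.3.

Now $w_0a(\alpha)n^-(1)=n(-1/\alpha)w_0a(\alpha)$. When $y=\xi$, every nonzero term has $1/\alpha\in\fd^{-1}$, so that $\psi_\infty(-1/\alpha)=1$. Moreover $n^-(1)a(\xi)\in a(\xi)K$. The lemma follows.
\end{proof}

Let $\cD_\infty=B(F_\infty)n^-(F_\infty)$ and $\cD=B(\A_f)K\times\cD_\infty$. The set $\cD$ is open and left $B(F)$-invariant, and $G(F)\cD=G(\A)$ by weak approximation. For $T\ge1$ put
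$$y_T=T^{-1/d}\in F_\infty^\times,\qquad U_T(g)=U(g\,a(y_T)).$$

For $b\in B(\A_f)K$ let $\Phi_b(t)=W_f(a(t)b)$, a function on $\A_f^\times$. At all primes outside some finite set $Q$ its local factor is $e_\fp(t)=\lambda(\fp^k)\N\fp^{-k/2}$, where $k=\operatorname{ord}_\fp t$. For a finite linear combination $\Phi$ of the $\Phi_b$, and $Q$ large, put
$$\|\Phi\|^2=\prod_{\fp\in Q}Z_\fp^{-1}\int_{F_Q^\times}|\Phi(t)|^2\,d^\times t,$$
where each $\cO_\fp^\times$ has volume one. This does not depend on $Q$, and $\|\Phi_b\|=1$.

\begin{lemma}\label{l:local}
Let $\Phi$ be such a combination, and suppose that $|\Phi|$ is $\widehat\cO^\times$-invariant. For compact $\Omega\subset\cD_\infty$,
$$\limsup_{T\to\infty}\int_\Omega\Big|\sum_{\alpha\in F^\times}\Phi(\alpha)W\big(a(\alpha)h\,a(y_T)\big)\Big|^2dh\ll_W\operatorname{vol}(\Omega)\,\|\Phi\|^2.$$
\end{lemma}

\begin{proof}
For $h=n(x)a(y)n^-(s)$ the sum is $\sum_\alpha b_\alpha\psi_\infty(\alpha x)$, where $b_\alpha=\Phi(\alpha)W(a(\alpha yy_T)n^-(sy_T))$ is supported on a fixed lattice. Since $|\Phi(\alpha)|$ depends only on the ideal $\alpha\cO$, we may use \eqref{e:Wbound} to bound $\sum|b_\alpha|^2$ by a sum over all fractional ideals. Lemma~\ref{l:mean}(2), applied to the part of the ideal outside $Q$, gives $\limsup\sum|b_\alpha|^2\ll\|\Phi\|^2$.

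For fixed $\beta\ne0$ we have $\sum_\alpha|b_\alpha b_{\alpha+\beta}|\to0$. Indeed, Proposition~\ref{p:shift} handles the range $\eps T\le\|\alpha\|^d\le T/\eps$, and by \eqref{e:Wbound} and Cauchy's inequality the rest is small with $\eps$. These estimates are uniform for $y,s$ in compact sets. So for $\phi\in C_c^\infty(F_\infty)$, dominated convergence in $\beta$ gives
$$\int\phi(x)\Big|\sum_\alpha b_\alpha\psi_\infty(\alpha x)\Big|^2dx=\int\phi(x)\,dx\ \sum_\alpha|b_\alpha|^2+o(1).$$
Majorize the characteristic function of $\Omega$ by a smooth function and integrate in the remaining variables.
\end{proof}

\begin{proposition}\label{p:approx}{\bf (Asymptotic automorphy)}
Let $\gamma\in G(F)$ and let $\Omega\subset\cD\cap\gamma^{-1}\cD$ be compact. Then
$$\lim_{T\to\infty}\int_\Omega|U_T(\gamma g)-U_T(g)|^2\,dg=0.$$
\end{proposition}

\begin{proof}
By the Bruhat decomposition we may assume that $\gamma=w_0$. Suppose that $b$ and $w_0b$ both lie in $B(\A_f)K$. Call $b$ {\it good} if the assertion holds for all $\Omega$ lying over $bK$. We must show that every such $b$ is good.

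Modulo $Z(\A_f)K$ we have $b=n(z)a(y)$, where $z$ may be changed by an element of $y\widehat\cO$. The bottom row of $w_0b$ is $-(y,z)$, so $y/z\in\fn\cO_\fp$ for $\fp\mid\fn$. At any other prime with $z_\fp\in y_\fp\cO_\fp$ we may take $z_\fp=y_\fp$. Hence we may assume that
$$b=b(z):=n(z)a(z\xi),$$
where $z,\xi\in\A_f^\times$ and $\xi$ generates an ideal $\fc$ divisible by $\fn$. Fix $\xi$. The coset $b(z)K$ is unchanged when $z$ is multiplied by an element of $\widehat\cO^\times$ congruent to $1$ modulo $\fc$. Also $b(\alpha z)=a(\alpha)b(z)$ for $\alpha\in F^\times$. So whether $b(z)$ is good depends only on the ray class of $z$ modulo $\fc$. The trivial class is good, by Lemma~\ref{l:second} and the identity $n^-(1)=n(1)w_0^{-1}n(1)$.

Call a ray class $C$ {\it popular} if $\sum_{\fp\in C}|\lambda(\fp)|^2/\N\fp=\infty$. By Lemma~\ref{l:div}, the popular classes generate the ray class group. It therefore suffices to show that if $C$ is popular and $zC$ is good, then $z$ is good.

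Let $b=b(z)$ and $b_\fp=b(z\varpi_\fp)$. For all but finitely many $\fp$, the function $\Phi_{b_\fp}$ is obtained from $\Phi_b$ by replacing the factor $e_\fp(t)$ with $e_\fp(t\varpi_\fp)$. Since $w_0a(\varpi_\fp)=\varpi_\fp\, a(\varpi_\fp^{-1})w_0$, the function $\Phi_{w_0b_\fp}$ is obtained from $\Phi_{w_0b}$ by replacing $e_\fp(t)$ with $\omega(\fp)e_\fp(t/\varpi_\fp)$. Consequently
$$\langle\Phi_{b_\fp},\Phi_b\rangle=\frac{\lambda(\fp)}{\sqrt{\N\fp}}+O(\N\fp^{-9/8}),\qquad
\langle\Phi_{w_0b_\fp},\Phi_{w_0b}\rangle=\frac{\omega(\fp)\ov{\lambda(\fp)}}{\sqrt{\N\fp}}+O(\N\fp^{-9/8}).$$
By (a), the two main terms are equal. Take a finite set of such primes in $C$, let $L=\sum|\lambda(\fp)|^2/\N\fp$ be the sum over this set, and put $u_\fp=\ov{\lambda(\fp)}/(L\sqrt{\N\fp})$. The components of the $\Phi_{b_\fp}$ orthogonal to $\Phi_b$ are mutually orthogonal, because they modify different local factors. The same is true with $w_0b$ in place of $b$. As $\sum|u_\fp|^2=1/L$, we obtain
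$$\Big\|\sum_\fp u_\fp\Phi_{b_\fp}-\Phi_b\Big\|^2+\Big\|\sum_\fp u_\fp\Phi_{w_0b_\fp}-\Phi_{w_0b}\Big\|^2\ll\frac1L .$$
Each of these two functions is an additive character times a $\widehat\cO^\times$-invariant function, so Lemma~\ref{l:local} applies. It shows that, on a compact subset of $\cD_\infty\cap w_0^{-1}\cD_\infty$,
$$U_T(w_0b,w_0h)-U_T(b,h)=\sum_\fp u_\fp\big(U_T(w_0b_\fp,w_0h)-U_T(b_\fp,h)\big)$$
up to an error whose mean square is $O(1/L)$ for large $T$. Each $b_\fp$ is good, so the right side tends to zero in mean square. Since $L$ can be taken arbitrarily large, $b$ is good.
\end{proof}

\section{Correlation with the cuspidal spectrum}\label{s:corr}

From now on $\fm$ and $\fp$ denote ideals prime to $\fn$, and $c=c_\fn$. Give $X=Z(\A)G(F)\bs G(\A)/K$ volume one, and let $L^2(X,\omega)$ be the corresponding space of functions with central character $\omega$. We write $R$ for right translation. Normalize the measure on $F_\infty^\times$ so that $\{t\in F^\times\bs\A^\times:1\le|t|\le e\}$ has volume one. Fix a smooth probability density $\kappa$ on $F_\infty$, supported in $\|s\|\le1$, and put
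$$\varphi_N(t,s)=\int_{F\bs\A}\varphi\big(n(x)a(t)n^-(s)\big)dx,\qquad
\mathcal A_h(\varphi)=\int_{F_\infty}\kappa(s)\int_{h\le|t|\le eh}\varphi_N(t,s)\,d^\times t\,ds,$$
where $t$ runs over $F^\times\bs\A^\times$. For any $g$, the number of $\gamma\in B(F)\bs G(F)$ such that $\gamma g$ has Iwasawa height $\gg h$ is $O(1+1/h)$. So for $\varphi\ge0$ on $X$,
\begin{equation}\label{e:mult}
\int_{\|s\|\le2}\int_{|t|\ge h}\varphi_N(t,s)\,\frac{d^\times t}{|t|}\,ds\ll\Big(1+\frac1h\Big)\int_X\varphi .
\end{equation}
Expanding closed horospheres become equidistributed, which gives
\begin{equation}\label{e:equi}
\lim_{h\to0}\mathcal A_h(\varphi)=\int_X\varphi
\end{equation}
for $\varphi\in C_c(X)$. By \eqref{e:mult}, the same holds for all $\varphi\in L^1(X)$.

Let $\Sigma$ consist of $\infty$ and the primes dividing $\fn$. Choose an idele $t_\fm$, trivial at $\Sigma$, such that $t_\fm\fd$ agrees with $\fm$ outside $\Sigma$. Let $\sigma$ be cuspidal, and let $\Xi\in\sigma$ be spherical outside $\Sigma$. Its Whittaker function satisfies $W_\Xi(a(t_\fm)g)=\lambda_\sigma(\fm)\N\fm^{-1/2}W_\Xi(a(t_\cO)g)$ for $g\in G(F_\Sigma)$. Parseval's identity, \eqref{e:equi}, and the invariance of the inner product in the Kirillov model give the Rankin--Selberg formula
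\begin{equation}\label{e:RSnorm}
\|\Xi\|^2=R_\sigma\int_{F_\Sigma^\times}|W_\Xi(a(t_\cO y))|^2\,d^\times y,\qquad R_\sigma=\lim_{x\to\infty}\frac1x\sum_{\N\fm\le x}|\lambda_\sigma(\fm)|^2.
\end{equation}

The algebra $\mathfrak{sl}_2(F_\infty)\otimes_\R\C$ has one factor for each embedding $\iota:F\to\C$. In this factor put $E_\iota^+=\sm0100$, $E_\iota^0=\frac12\sm100{-1}$ and $E_\iota^-=\sm0010$. The Casimir operator is
\begin{equation}\label{e:casimir}
\Delta_\iota=(E_\iota^0)^2-E_\iota^0+E_\iota^+E_\iota^-.
\end{equation}
Let $\cF(Q)$ be the finite set of cuspidal $\sigma$ with central character $\omega$ and conductor dividing $\fn$ on which every $\Delta_\iota$ acts by a scalar of absolute value at most $Q^{1/d}$. Finally, put
$$S_\sigma(T)=\frac1T\sum_{\N\fm\le T}\lambda(\fm)\ov{\lambda_\sigma(\fm)}.$$

\begin{proposition}\label{p:corr}
For every $\eps>0$ there is $C$ with the following property. For every $H\ge1$ and all sufficiently large $T$, there are weights $0\le w_\sigma\le1/R_\sigma$ on $\cF(T\log T)$ such that $\sum_\sigma w_\sigma|S_\sigma(T)|^2\ge c-\eps$, and such that for all $Y\ge1$ and all complex numbers $b_\fm$,
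\begin{equation}\label{e:LS}
\sum_\sigma w_\sigma\Big|\sum_{\N\fm\le Y}b_\fm\ov{\lambda_\sigma(\fm)}\Big|^2\le C\Big(Y+\frac TH\Big)\sum_{\N\fm\le Y}|b_\fm|^2.
\end{equation}
\end{proposition}

\begin{proof}
Scale $W$ so that $v_0(y)=\mathbf W(a(t_\cO y))$ is a unit vector in $L^2(F_\Sigma^\times)$. Choose a unit vector $v\in C_c(F_\Sigma^\times)$ with $c|\langle v_0,v\rangle|^2>c-\eps$. Put $T_0=T/H$ and
$$\cL_\fm(\Xi)=\N\fm^{1/2}\int_{F_\infty}\int_{F_\Sigma^\times}W_\Xi\big(a(t_\fm y/y_{T_0})\,n^-(s)\big)\,\ov{v(y)}\,\kappa(s)\,d^\times y\,ds.$$
The ideles $t=t_\fm y/y_{T_0}$ which occur here have $|t|\asymp_vT_0/\N\fm$. So the inequalities of Cauchy and Bessel, together with \eqref{e:mult}, give
\begin{equation}\label{e:bessel}
\sum_{\N\fm\le Y}|\cL_\fm(\Xi)|^2\ll_v(Y+T_0)\|\Xi\|^2,\qquad\big(\Xi\in L^2(X,\omega)\big).
\end{equation}
On $\sigma^K$ we have $\cL_\fm=\lambda_\sigma(\fm)\cL_\cO$. Let $w_\sigma$ be the square of the norm of $\cL_\cO$ on $\sigma^K$. Then $w_\sigma\le1/R_\sigma$ by \eqref{e:RSnorm}. Inequality \eqref{e:LS} follows from \eqref{e:bessel} by duality, with $C$ depending only on $v$. It remains to show that, for fixed $H$,
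\begin{equation}\label{e:goal}
\liminf_{T\to\infty}\sum_\sigma w_\sigma|S_\sigma(T)|^2\ge c\,|\langle v_0,v\rangle|^2.
\end{equation}
We work along a sequence which attains the lower limit.

\vskip 5pt
{\bf Step 1: An automorphic approximation.} By Lemma~\ref{l:local}, after passing to a subsequence, the measures $|U_{T_0}|^2dg$ converge weakly on $\cD$ to $\rho\,dg$ for a bounded function $\rho$. By Proposition~\ref{p:approx}, $\rho$ descends to $X$. Parseval's identity, \eqref{e:Wbound} and Lemma~\ref{l:mean}(2) give $\mathcal A_h(|U_{T_0}|^2)\to c\|v_0\|^2=c$. Thus $\mathcal A_h(\rho)=c$ for every $h$, and \eqref{e:equi} shows that $\int_X\rho=c$.

Choose a smooth function $f\ge0$ of compact support on $Z(\A)\bs\cD/K$ such that $f^\sharp(g)=\sum_\gamma f(\gamma g)$ is at most $1$, and is equal to $1$ on a prescribed compact subset of $X$. Here $\gamma$ runs over $Z(F)\bs G(F)$. Define
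$$\Psi(g)=\sum_\gamma f(\gamma g)\,U_{T_0}(\gamma g).$$
By Proposition~\ref{p:approx},
\begin{equation}\label{e:PsiU}
\Psi-f^\sharp U_{T_0}\to0\quad\text{in mean square on compact subsets of }\cD.
\end{equation}
Unfolding gives $\|\Psi\|^2=\int fU_{T_0}\ov\Psi\to\int_X(f^\sharp)^2\rho\le c$.

\vskip 5pt
{\bf Step 2: The spectrum of $\Psi$.} The function $U_{T_0}$ is an eigenfunction of $\Delta_\iota$ with a fixed eigenvalue. Since $\operatorname{Ad}a(y_{T_0})^{-1}$ has norm $O(T^{1/d})$, Lemma~\ref{l:local} shows that the first derivatives of $U_{T_0}$ have norm $O(T^{1/d})$ on compact sets. Hence $\|\Delta_\iota\Psi\|\ll_fT^{1/d}$. The projection of $\Psi$ to the cuspidal representations outside $\cF(T\log T)$ therefore tends to zero.

Let $q=\N\fp_0$, and let $\mathcal U=q^{-1/2}\sum_xR(g_x)$, where $g_x=n(x)a(\varpi_{\fp_0})\in G(F_{\fp_0})$ and $x$ runs modulo $\fp_0$. The group $K$ permutes the cosets $g_xK$, and (c) gives $\mathcal UU_{T_0}=\lambda(\fp_0)U_{T_0}$. By \eqref{e:PsiU}, $\mathcal U\Psi-\lambda(\fp_0)\Psi$ is asymptotic to
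$$q^{-1/2}\sum_x\big(f^\sharp(gg_x)-f^\sharp(g)\big)U_{T_0}(gg_x).$$
As $\rho$ is bounded, $\limsup\|\mathcal U\Psi-\lambda(\fp_0)\Psi\|^2\ll\operatorname{vol}\{f^\sharp\ne1\}$.

The non-cuspidal spectrum consists of characters and of representations induced from unitary characters. Their local components at $\fp_0$ have spaces of $K$-fixed vectors of bounded dimension. On these spaces $\mathcal U$ has norm at most $q^{1/2}$, and its eigenvalues have absolute value $0$, $1$ or $q^{1/2}$. Since $0<|\lambda(\fp_0)|<1$, the operator $\mathcal U-\lambda(\fp_0)$ has a bounded inverse on the non-cuspidal spectrum. Let $\Psi'=\sum_\sigma\Psi_\sigma$ be the projection of $\Psi$ to $\cF(T\log T)$. Given $\eps'>0$, we conclude that $\limsup\|\Psi-\Psi'\|\le\eps'$, provided that $f^\sharp=1$ on a large enough compact set.

\vskip 5pt
{\bf Step 3: Fourier coefficients.} Modulo $B(F)$, the points which occur in $\cL_\fm$ for $\eps'T\le\N\fm\le T$ lie in a compact subset of $\cD$ independent of $T$. We may assume that $f^\sharp=1$ there. By \eqref{e:PsiU} and Bessel's inequality, the sum of $|\cL_\fm(\Psi-U_{T_0})|^2$ over this range is $o(T)$. Directly from the definitions, $\cL_\fm(U_{T_0})=\lambda(\fm)(\langle v_0,v\rangle+o(1))$, uniformly in $\fm$. Using \eqref{e:bessel} for $\Psi-\Psi'$ and for the range $\N\fm<\eps'T$, we get
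$$\sum_\sigma\ov{S_\sigma(T)}\,\cL_\cO(\Psi_\sigma)=\frac1T\sum_{\N\fm\le T}\ov{\lambda(\fm)}\,\cL_\fm(\Psi')=c\,\langle v_0,v\rangle+O_v(\sqrt{\eps'})+o(1).$$
The left side is at most $\|\Psi\|\big(\sum w_\sigma|S_\sigma(T)|^2\big)^{1/2}$ in absolute value, and $\|\Psi\|^2\le c+o(1)$. Letting $\eps'\to0$ proves \eqref{e:goal}.
\end{proof}

\section{A Matom\"aki--Radziwi\l\l{} theorem for cusp forms}\label{s:MR}

The proof of the next proposition follows the iterative scheme of \cite{MR}, with \eqref{e:LS} in place of the mean value theorem for Dirichlet polynomials.

\begin{proposition}\label{p:MR}
Given $C\ge1$ and $0<\delta,\eps<1$, there is $H$ such that the following holds for all large $T$. If nonnegative weights $w_\sigma$ on $\cF(T\log T)$ satisfy \eqref{e:LS}, then there is a subset $\mathcal E$ with
$$\sum_{\sigma\in\mathcal E}w_\sigma\le T^\delta\qquad\text{and}\qquad\sum_{\sigma\notin\mathcal E}w_\sigma|S_\sigma(T)|^2\le\eps.$$
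\end{proposition}

\begin{proof}
Let $u$ be a large integer, let $u_j=u^{4^j}$ and $H=\exp(u_1^2)$, and let $J$ be the largest $j$ with $u_j\le(\log T)^{1/4}$. For $1\le j\le J$ let $I_j$ be the set of primes with $u_j\le\log\N\fp<u_j^2$. Divide $I_j$ into at most $u_j^3$ blocks $[P]=\{\fp:P\le\N\fp<Pe^{1/u_j}\}$. Let $\nu_j(\fm)$ be the number of primes of $I_j$ which divide $\fm$, and put
$$A_P(\sigma)=\frac1P\sum_{\fp\in[P]}\lambda(\fp)\ov{\lambda_\sigma(\fp)},\qquad
B_P(\sigma)=\frac PT\sum_{\substack{\N\fm\le T/P\\ \fp\nmid\fm\text{ for }\fp\in[P]}}\frac{\lambda(\fm)\ov{\lambda_\sigma(\fm)}}{1+\nu_j(\fm)}.$$
Summing over the blocks of $I_j$ gives $\sum_PA_PB_P=T^{-1}\sum_\fm\vartheta(\fm)\lambda(\fm)\ov{\lambda_\sigma(\fm)}$, where $0\le\vartheta\le1$ and $\vartheta(\fm)=0$ for $\N\fm>Te^{1/u_j}$. For $\N\fm\le T$ we have $\vartheta(\fm)=1$, unless $\fm$ has no prime factor in $I_j$, or has two prime factors (counted with multiplicity) in one block. Each of these two exceptional sets contributes $O(T/u_j)$ to $\sum|\lambda(\fm)|^2$. For the first this is Lemma~\ref{l:mean}(1). For the second we use that $\sum_{m\le\log\N\fp<m+1}|\lambda(\fp)|^2/\N\fp\ll1/m$. By Lemma~\ref{l:mean}(2), the range $T<\N\fm\le Te^{1/u_j}$ also contributes $O(T/u_j)$. So \eqref{e:LS} gives
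\begin{equation}\label{e:ramare}
\sum_\sigma w_\sigma\Big|S_\sigma(T)-\sum_{[P]\subset I_j}A_P(\sigma)B_P(\sigma)\Big|^2\ll\frac C{u_j}.
\end{equation}

We need a bound for high moments. Let $[Q]$ be a block, let $k\ge1$, and let $B=\sum_{\N\fm\le Y}b_\fm\ov{\lambda_\sigma(\fm)}$ with $|b_\fm|\le|\lambda(\fm)|$. Let $\Omega(\fm)$ count the prime factors of $\fm$ in $[Q]$ with multiplicity. By the Hecke relations for $\sigma$, multiplication by $A_Q$ acts on the vector $(b_\fm)$ as a sum of two operators, which raise and lower $\Omega$ by one. The coefficients of $A_Q$ have square sum $O(1/Q)$. So by Cauchy's inequality both operators have norm $O(\sqrt{(m+1)/Q})$ on vectors supported where $\Omega=m$. We have $(m+k)^k\le k!\,e^{m+k}$, and $\sum_{\N\fm\le Y}|\lambda(\fm)|^2e^{\Omega(\fm)}\ll Y$ by Lemma~\ref{l:mean}(1). Hence the coefficients of $A_Q^kB$ have square sum at most $(O(k)/Q)^kY$. They are supported on $\N\fm\le(eQ)^kY$. If $Q^kY\ge T$, it follows from \eqref{e:LS} that
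\begin{equation}\label{e:moment}
\sum_\sigma w_\sigma|A_Q^kB|^2\le C\,(C_1k)^k\,Y^2,
\end{equation}
where $C_1$ depends only on $\lambda$.

Put $\alpha_j=\frac\delta4(1-\frac1{2j})$. Say that $\sigma$ is {\it $j$-flat} if $|A_P(\sigma)|\le P^{-\alpha_j}$ for every block of $I_j$. Let $\cF_j$ be the set of $\sigma$ for which $j$ is the least such index, and let $\mathcal E$ be the set of $\sigma$ which are not $j$-flat for any $j\le J$.

For a block of $I_1$ we have $P\le H$, so that $\sum w_\sigma|B_P|^2\ll C$ and $\sum_{\cF_1}w_\sigma|A_PB_P|^2\ll CP^{-\delta/4}$. Now let $j\ge2$ and $[P]\subset I_j$. For each $\sigma\in\cF_j$ there is a block $[Q]\subset I_{j-1}$ with $|A_Q(\sigma)|>Q^{-\alpha_{j-1}}$. Apply \eqref{e:moment} with $Y=T/P$ and $k=\lceil\log P/\log Q\rceil$. This gives
$$\sum_{\sigma\in\cF_j}w_\sigma|A_PB_P|^2\le C\sum_{[Q]\subset I_{j-1}}P^{-2\alpha_j}(PQ)^{2\alpha_{j-1}}(C_1k)^k.$$
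Here $\alpha_j-\alpha_{j-1}\ge\delta/(8j^2)$, while $Q\,(C_1k)^k\le P^{O(\log u_j/u_{j-1})}$. So if $u$ is large in terms of $\delta$, then for every $j\ge1$,
$$\sum_{\sigma\in\cF_j}w_\sigma\Big|\sum_{[P]\subset I_j}A_PB_P\Big|^2\ll Cu_j^7\exp\Big(-\frac{\delta u_j}{8j^2}\Big)\ll\frac C{u_j}.$$
Together with \eqref{e:ramare}, this bounds the sum over $\sigma\notin\mathcal E$ by $O(C/u)$, which is less than $\eps$ for large $u$.

Finally, apply \eqref{e:moment} to the blocks $[Q]\subset I_J$, with $B=1$, $Y=1$ and $k=\lceil\log T/\log Q\rceil$. Since $u_J>(\log T)^{1/16}$, we have $(C_1k)^k=T^{o(1)}$. No $\sigma\in\mathcal E$ is $J$-flat, so $\sum_{\mathcal E}w_\sigma\le T^{2\alpha_J+o(1)}\le T^\delta$.
\end{proof}

\section{Rankin--Selberg sums beyond the convexity range}\label{s:RS}

We recall the bounds of Iwaniec \cite{Iwaniec} and Hoffstein--Lockhart \cite{HL}, which hold over any fixed number field. For $\sigma\in\cF(Q)$, $Q\ge2$ and $x>0$,
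\begin{equation}\label{e:IHL}
\sum_{\N\fm\le x}|\lambda_\sigma(\fm)|^2\ll_\eps Q^\eps x,\qquad R_\sigma\gg_\eps Q^{-\eps}.
\end{equation}
The convexity bound gives the following estimate on $\cF(Y^{1-\delta})$. We need a family slightly larger than $\cF(Y)$.

\begin{theorem}\label{t:RS}
There is $\delta_0>0$ such that for all $Y\ge2$ and all $\sigma,\sigma'\in\cF(Y^{1+\delta_0})$,
$$\frac1Y\sum_{\N\fm\le Y}\lambda_\sigma(\fm)\ov{\lambda_{\sigma'}(\fm)}=\mathbf 1_{\sigma=\sigma'}R_\sigma+O(Y^{-\delta_0}).$$
\end{theorem}

\begin{proof}
Let $\delta>0$ be small, let $\sigma,\sigma'\in\cF(Y^{1+\delta})$, and put $y=Y^{1/d}$. Let $V$ be a smooth function supported in $[\frac14,2]$ with $V^{(j)}\ll_jy^{j\delta}$. We will show that
\begin{equation}\label{e:smooth}
\sum_\fm\frac{\lambda_\sigma(\fm)\ov{\lambda_{\sigma'}(\fm)}}{\N\fm}V\Big(\frac{\N\fm}Y\Big)=\mathbf 1_{\sigma=\sigma'}R_\sigma\int V(u)\frac{du}u+O(y^{-\delta}).
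\end{equation}
This is enough. The case $\sigma=\sigma'$ bounds sums over intervals of length $Yy^{-\delta}$, so the smoothing may be removed by Cauchy's inequality. We then add dyadic ranges down to $Y^{1-\delta/4}$, and use \eqref{e:IHL} for what remains.

In this proof we replace $\fn$ by $\fn^3$ in the definition of $X$. Let $v$ be a smooth bump function on $F_\infty^\times$, of $L^2$-norm one and width $y^{-1/4}$, centered at $1$. By the theory of the Kirillov model there is a smooth vector $\Xi\in\sigma$ of level $\fn^3$ such that
$$W_\Xi(a(t))=\lambda_\sigma(\fm)\,\N\fm^{-1/2}\,v(t_\infty/y)$$
when $\fm=t_f\fd$ is integral and prime to $\fn$, and $W_\Xi(a(t))=0$ otherwise. Define $\Xi'\in\sigma'$ in the same way. By \eqref{e:RSnorm} and \eqref{e:IHL}, $\|\Xi\|^2=R_\sigma=y^{o(1)}$. By Parseval's identity, the left side of \eqref{e:smooth} is $I+O(y^{2\delta-1/4})$, where
$$I=\int_{F^\times\bs\A^\times}V\Big(\frac{\N\fd}{|t|}\Big)\,(\Xi\,\ov{\Xi'})_N(t,0)\,d^\times t.$$

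\vskip 5pt
{\bf Step 1: $\Xi$ is nearly an eigenvector of the lower unipotent group.} Use the variable $\xi=t_\infty/y$ in the Kirillov model. Then $E_\iota^+$ is multiplication by $2\pi iy\xi_\iota$, and $E_\iota^0$ is $\xi_\iota\,\partial/\partial\xi_\iota$ plus a constant depending on $\omega$. Let $\mu_\iota$ be the eigenvalue of $\Delta_\iota$ on $\sigma$, so that $|\mu_\iota|\le y^{1+\delta}$. By \eqref{e:casimir},
$$D_\iota:=E_\iota^--\frac{\mu_\iota}{2\pi iy}=\frac1{2\pi iy}\Big(\mu_\iota(\xi_\iota^{-1}-1)-\xi_\iota^{-1}\big((E_\iota^0)^2-E_\iota^0\big)\Big).$$
On bump functions of width $y^{-1/4}$ centered at $1$, each application of $D_\iota$ gains a factor $y^{\delta-1/4}$. Unitarity gives $\ov{\mu_\iota}=\mu_{\bar\iota}$, so $e_\sigma(s)=\exp\big(\sum_\iota\mu_\iota s_\iota/(2\pi iy)\big)$ is a unitary character of $F_\infty$. It has frequency $O(y^\delta)$, and
\begin{equation}\label{e:eigen}
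\big\|R(n^-(s))\Xi-e_\sigma(s)\Xi\big\|\ll\|s\|\,y^{\delta-1/4}\,\|\Xi\|.
\end{equation}

The same bound holds for $\|s\|\le1$ after restriction to the set of points $n(x)a(t)$ with $|t|\asymp1$. To see this, apply the Sobolev inequality in $s$ to $\ov{e_\sigma(s)}\,\Xi(n(x)a(t)n^-(s))$. Its derivatives in $s$ are given by products of the $D_\iota$, and \eqref{e:mult} bounds their mean squares by norms on $X$. Put $e=e_\sigma\ov{e_{\sigma'}}$. It follows that $I=\langle h\Xi,\Xi'\rangle+O(y^{2\delta-1/4})$, where $h\in C_c^\infty(X)$ is the incomplete Eisenstein series determined by
$$\int_Xh\varphi=\int_{F_\infty}\kappa(s)\ov{e(s)}\int_{F^\times\bs\A^\times}V\Big(\frac{\N\fd}{|t|}\Big)\varphi_N(t,s)\,d^\times t\,ds.$$
The function $h$ is bounded, and its derivatives of order $j$ are $O(y^{j\delta})$. The constant $\int_Xh$ contributes the main term of \eqref{e:smooth}. The $SL(2,F_\infty)$-invariant functions on $X$ are spanned by the characters $\chi\circ\det$ with $\chi^2=1$, and the formula above shows that $h_0=h-\int_Xh$ is orthogonal to all of them. We must bound $\langle h_0\Xi,\Xi'\rangle$.

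\vskip 5pt
{\bf Step 2: Mass in the cusps.} Let $\operatorname{ht}(g)$ be the largest Iwasawa height of a $G(F)$-translate of $g$. Let $\Xi_1$ be any translate of $\Xi$ by $G(F_\infty)$. Unfolding, with $k$ running over the standard maximal compact subgroup, and then using \eqref{e:IHL} and \eqref{e:RSnorm}, we get
\begin{equation}\label{e:cuspmass}
\int_{\operatorname{ht}>M}|\Xi_1|^2\ll\int_k\int_{F_\Sigma^\times}|W_{\Xi_1}(a(t_\cO t)k)|^2\,\frac1{|t|}\sum_{\N\fm\ll|t|/M}|\lambda_\sigma(\fm)|^2\,d^\times t\,dk\ll\frac{y^\delta}M.
\end{equation}

\vskip 5pt
{\bf Step 3: Averaging along horospheres.} We argue as in \cite{Venkatesh}, \S3. The spectral gap on $X$ has two standard consequences, for suitable constants $\beta,A,\ell>0$. First,
$$\langle R(n^-(s))h_0,h_0\rangle\ll(1+\|s\|)^{-\beta}\|h_0\|_{C^\ell}^2,$$
and we may take $\beta<1$. Second, by the thickening argument of \cite{KM}, for smooth $\varphi\ge0$ and $L\ge1$,
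\begin{equation}\label{e:KM}
\int\kappa(s)\,\varphi\big(g\,n^-(Ls)\big)\,ds\ll\int_X\varphi+\operatorname{ht}\big(g\,a(1/L)\big)^AL^{-\beta}\|\varphi\|_{C^\ell}.
\end{equation}

Let $1\le M\le y^{1/8}$, and let $h_1$ be the average of $e(s)R(n^-(s))h_0$ over $\|s\|\le M$. Then $h_1$ is bounded. After enlarging $A$ we have $\|h_1\|_2^2\ll y^{O(\delta)}M^{-\beta}$ and $\||h_1|^2\|_{C^\ell}\ll y^{O(\delta)}M^A$. By \eqref{e:eigen},
$$\langle h_0\Xi,\Xi'\rangle=\langle h_1\Xi,\Xi'\rangle+O(y^{2\delta-1/8}),\qquad\text{and}\qquad|\langle h_1\Xi,\Xi'\rangle|^2\le\|\Xi'\|^2\int_X|h_1|^2|\Xi|^2.$$
Using \eqref{e:eigen} again, we may replace $|h_1|^2$ in the last integral by its average in \eqref{e:KM}, with $L=y^{1/8}$, at a cost of $O(y^{2\delta-1/8})$. Where $\operatorname{ht}(g\,a(1/L))\le M$ we use \eqref{e:KM}. Elsewhere we use \eqref{e:cuspmass} with $\Xi_1=R(a(L))\Xi$. The result is
$$|\langle h_0\Xi,\Xi'\rangle|^2\ll y^{O(\delta)}\big(M^{-\beta}+M^{2A}y^{-\beta/8}+M^{-1}\big).$$
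Take for $M$ a small fixed power of $y$, and then take $\delta$ small enough. This proves \eqref{e:smooth}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

Write $\|b\|_T^2=T^{-1}\sum_{\N\fm\le T}|b(\fm)|^2$, so that $\|\lambda\|_T^2\to c$. We put $T=e^t$ throughout.

\vskip 5pt
{\bf Step 1: Approximation by few forms.} Fix $\delta>0$ and combine Propositions~\ref{p:corr} and~\ref{p:MR}. The $\sigma\in\mathcal E$ with $|S_\sigma(T)|<T^{-\delta}$ contribute at most $T^{-\delta}$. Since $w_\sigma\le1/R_\sigma$, we obtain
$$\liminf_{t\to\infty}\sum_{\sigma\in\mathcal J(t)}\frac{|S_\sigma(T)|^2}{R_\sigma}\ge c,\qquad\mathcal J(t)=\big\{\sigma\in\cF(T\log T):|S_\sigma(T)|\ge T^{-\delta}\big\}.$$
This remains true if $\delta$ tends to zero slowly enough with $t$, as we now assume. By Theorem~\ref{t:RS} and \eqref{e:IHL}, any $T^{\delta_0/2}$ of the sequences $\lambda_\sigma/\sqrt{R_\sigma}$ have Gram matrix $1+o(1)$ in operator norm. Bessel's inequality then shows that $\#\mathcal J(t)\le T^{o(1)}$, and that the sum above is at most $c+o(1)$.

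Put $x_\sigma(t)=S_\sigma(T)/R_\sigma$ for $\sigma\in\mathcal J(t)$, and $x_\sigma(t)=0$ otherwise. We regard $x(t)$ as a vector in the Hilbert space with norm $\|x\|^2=\sum_\sigma R_\sigma|x_\sigma|^2$. Let $E_t=\lambda-\sum_\sigma x_\sigma(t)\lambda_\sigma$. Expanding the square, we find that
\begin{equation}\label{e:few}
\|x(t)\|^2\to c,\qquad\|E_t\|_T\to0.
\end{equation}
Comparing two of these approximations on a common range, and using Theorem~\ref{t:RS}, gives
\begin{equation}\label{e:cont}
\sup_{|t'-t|\le2}\|x(t')-x(t)\|\to0.
\end{equation}

\vskip 5pt
{\bf Step 2: Multiplicativity at large primes.} The following argument is a vector-valued form of Elliott's dual Tur\'an--Kubilius inequality \cite{Elliott}. We may assume $\delta_0<1$. Put $\eta=\delta_0/4$ and fix $0<\eta'<\eta$. For a prime $\fp$ write $s=\log\N\fp$, and suppose that $\eta't\le s\le\eta t$. If $\fp\nmid\fm$, then
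$$\sum_\sigma\big(\lambda_\sigma(\fp)x_\sigma(t)-\lambda(\fp)x_\sigma(t-s)\big)\lambda_\sigma(\fm)=\lambda(\fp)E_{t-s}(\fm)-E_t(\fp\fm).$$
Take the mean square over $\N\fm\le T/\N\fp$ with $\fp\nmid\fm$. There are $T^{o(1)}$ forms on the left, and Theorem~\ref{t:RS} applies to them at this length. The condition $\fp\nmid\fm$ changes each inner product by $O(T^{o(1)}\N\fp^{-1/2})$, by \eqref{e:IHL} and \cite{BB}. Hence
$$\sum_\sigma R_\sigma\big|\lambda_\sigma(\fp)x_\sigma(t)-\lambda(\fp)x_\sigma(t-s)\big|^2\ll|\lambda(\fp)|^2\|E_{t-s}\|_{T/\N\fp}^2+\frac{\N\fp}T\sum_{\N(\fp\fm)\le T}|E_t(\fp\fm)|^2.$$

Let $\mu$ be the measure which gives $\fp$ the mass $|\lambda(\fp)|^2\log\N\fp/\N\fp$. By (b), the primes with $m\le s<m+1$ have total mass $1+o(1)$. When $\lambda(\fp)\ne0$, let $A_\fp$ be the diagonal operator with entries $\lambda_\sigma(\fp)/\lambda(\fp)$. By (a) and the unitarity of $\sigma$, these entries are real. Multiply the last inequality by $\log\N\fp/\N\fp$ and sum over $\fp$. Since $\sum_{\fp\mid\fm}\log\N\fp\le t$ for $\N\fm\le T$, \eqref{e:few} gives
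\begin{equation}\label{e:elliott}
\int_{\eta't\le s\le\eta t}r(t,\fp)^2\,d\mu(\fp)=o(t),\qquad r(t,\fp):=\|A_\fp x(t)-x(t-s)\|.
\end{equation}

\vskip 5pt
{\bf Step 3: The vector $x(t)$ is essentially constant.} Since $A_\fp$ is symmetric,
$$\langle x(t+s),x(t-s)\rangle=\langle A_\fp x(t+s),x(t)\rangle+O\big(r(t,\fp)\big)=\|x(t)\|^2+O\big(r(t,\fp)+r(t+s,\fp)\big).$$
All three vectors have square norm $c+o(1)$. Therefore
$$\|x(t+s)-x(t-s)\|^2\ll r(t,\fp)+r(t+s,\fp)+o(1).$$
Integrate over $t\le t_0$ and $\eta't\le s\le\eta t/2$, and apply \eqref{e:elliott}. By \eqref{e:cont} we may replace $\mu$ by Lebesgue measure in $s$. As $x$ is bounded we may then let $\eta'\to0$. Thus $\|x(t)-x(t')\|^2$ has integral $o(t_0^2)$ over the pairs $t,t'\le t_0$ whose ratio is within a factor $1+\eta/2$ of $1$. For any $\eps>0$, the interval $[\eps t_0,t_0]$ is covered by a chain of $O_\eps(1)$ intervals of this ratio, with consecutive overlaps of length $\gg\eps t_0$. The triangle inequality now gives
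\begin{equation}\label{e:const}
\int_0^{t_0}\!\!\int_0^{t_0}\|x(t)-x(t')\|^2\,dt\,dt'=o(t_0^2).
\end{equation}

\vskip 5pt
{\bf Step 4: A single form.} By \eqref{e:const}, all $t\in[t_0/4,t_0]$ outside a set of measure $o(t_0)$ satisfy
$$\int_0^t\|x(t)-x(t')\|^2\,dt'=o(t).$$
Take such a $t$. There is $t'=o(t)$ with $\|x(t)-x(t')\|=o(1)$, so $x(t)$ is concentrated on $\cF(e^{o(t)})$. Moreover, in \eqref{e:elliott} we may replace $x(t-s)$ by $x(t)$. Hence all but $o(1)$ of the mass of $x(t)$ is carried by representations $\sigma$ such that
\begin{equation}\label{e:close}
\sigma\in\cF(e^{o(t)}),\qquad\int_{\eta t/100\le s\le\eta t}\Big|\frac{\lambda_\sigma(\fp)}{\lambda(\fp)}-1\Big|^2d\mu(\fp)=o(t).
\end{equation}

Suppose that two distinct representations $\sigma,\sigma'$ satisfy \eqref{e:close}. Put $u=1/(\eta t)$. Then
$$\sum_\fp\frac{|\lambda_\sigma(\fp)+\lambda_{\sigma'}(\fp)|^2\log\N\fp}{\N\fp^{1+u}}\ge\frac{4(e^{-1/100}-e^{-1})+o(1)}u>\frac{2.4}u.$$
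On the other hand, let $\Pi=\sigma\boxplus\sigma'$. As $\sigma$ and $\sigma'$ are distinct and have the same central character, the only pole of $L(z,\Pi\times\widetilde\Pi)$ with $\operatorname{Re}z\ge1$ is a double pole at $z=1$. The coefficients of $-L'/L$ at the unramified primes are nonnegative, so the sum above is at most $-\operatorname{Re}\frac{L'}L(1+u)+O(1)$. In the Hadamard factorization every zero makes a negative contribution to this quantity, while the conductor and the gamma factors contribute $o(t)$. So the sum is at most $2/u+o(t)$, a contradiction.

Thus $x(t)$ has mass $c-o(1)$ on a single representation. By \eqref{e:const}, this representation is the same for all $t\in[t_0/4,t_0]$ outside a set of measure $o(t_0)$. Call it $\sigma(t_0)$. The intervals belonging to $t_0$ and $2t_0$ overlap in length $t_0/2$, so $\sigma(2t_0)=\sigma(t_0)$ for all large $t_0$. We have found one cuspidal representation $\sigma$, numbers $T_i\to\infty$ and scalars $x_i$ such that
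$$\|\lambda-x_i\lambda_\sigma\|_{T_i}\to0.$$

\vskip 5pt
{\bf Step 5: Equality of the coefficients.} Let $b_i=\lambda-x_i\lambda_\sigma$, and fix an ideal $\fa$ prime to $\fn$. For $\fm$ prime to $\fa$, multiplicativity gives
$$\big(\lambda(\fa)-\lambda_\sigma(\fa)\big)\lambda(\fm)=b_i(\fa\fm)-\lambda_\sigma(\fa)\,b_i(\fm).$$
Average the square of the absolute value over $\N\fm\le T_i/\N\fa$. The right side gives $o(1)$. By Lemma~\ref{l:mean}(2), the left side gives $c_{\fa\fn}|\lambda(\fa)-\lambda_\sigma(\fa)|^2+o(1)$, with $c_{\fa\fn}>0$. Hence $\lambda(\fa)=\lambda_\sigma(\fa)$. \qed

\end{document}
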